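\documentclass[10pt]{article}

\usepackage{amsmath,latexsym,amssymb,amsthm}

\numberwithin{equation}{section} \allowdisplaybreaks

\newtheorem{theorem}{\bf\normalsize Theorem}[section]
\newtheorem{lemma}[theorem]{\bf\normalsize Lemma}
\newtheorem{remark}[theorem]{\bf\normalsize Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title{A note on the Bernoulli property of log-concave random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be any countably infinite group. We show that a $\Gamma$-invariant log-concave random field is a factor of i.i.d.\ if and only if its covariance is absolutely continuous. In that case it is isomorphic to a Bernoulli shift as soon as $\Gamma$ acts faithfully. Neither amenability nor soficity is assumed.
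\end{abstract}

\noindent{\small\textbf{AMS Subject Classification: Primary 37A35; Secondary 52A23, 60G60, 60H10}}

\section{Introduction}
\subsection{\normalsize the main results}

A basic problem of ergodic theory is to recognize the Bernoulli shifts, and their factors, among naturally given random fields. Over amenable groups Ornstein's theory supplies criteria. Over non-amenable groups no such criteria are known, and the problem is open for many concrete models; see Bowen \cite{Bo20} and Lyons \cite{Ly17}. In this note we solve it for log-concave fields over every countably infinite group.

Let $\Gamma$ be such a group and let $d\geq 1$. The group acts on $V=\Gamma\times\{1,\dots,d\}$ by left multiplication. A real random field $X=(X_v)_{v\in V}$ is \emph{invariant} if $(X_{gv})_{v\in V}$ has the law of $X$ for every $g\in\Gamma$. It is \emph{log-concave} if all its finite dimensional marginals are log-concave, degenerate ones being allowed (Borell \cite{B74}). We subtract the mean and always assume that $X$ is centered. Write $\Sigma(u,v)=\E X_uX_v$.

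The group acts orthogonally on the closed linear span $H(X)\subseteq L^2$ of the $X_v$. We call the covariance \emph{absolutely continuous} if this representation is contained in a multiple of the regular representation. This is a property of $\Sigma$ alone. It holds when $\Sigma$ is a bounded operator on $\ell^2(V)$. For $\Gamma=\mathbb{Z}^k$ it means that the spectral measure has a density. We call $X$ \emph{faithful} if the representation is faithful.

A \emph{factor of i.i.d.} is the image of the Bernoulli shift $([0,1],dx)^\Gamma$ under an equivariant measurable map. Our main result is the following.

\begin{theorem}\label{main}
Let $X$ be an invariant log-concave field on $V$. The following are equivalent.

\emph{(a)} The covariance of $X$ is absolutely continuous.

\emph{(b)} $X$ is a factor of i.i.d.

\noindent If $X$ is faithful, they are also equivalent to

\emph{(c)} $X$ is isomorphic to the Bernoulli shift $([0,1],dx)^\Gamma$.
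\end{theorem}

Faithfulness is necessary for (c). Under (a) it is automatic if $X\neq0$ and $\Gamma$ has no nontrivial finite normal subgroup. Log-concavity cannot be dropped: an i.i.d.\ Gaussian field multiplied by a common random scale has diagonal covariance and is not ergodic. For non-amenable groups we know of no earlier proof of (a)$\Rightarrow$(c) even when $X$ is Gaussian. A non-Gaussian example is given in Remark \ref{ex}.

The factor map in (b) is explicit. Let $W=(W(v))_{v\in V}$ be independent standard Brownian motions, independent of $X$. Set
\begin{align}\label{inn}
\theta_t=tX+W_t,\qquad \cF_t=\sigma(\theta_s:s\leq t),\qquad a_t=\E[X\,|\,\cF_t],\qquad B_t=\theta_t-\int_0^ta_s\,ds.
\end{align}
By L\'evy's theorem, the coordinates of the innovation process $B$ are independent standard $(\cF_t)$-Brownian motions.

\begin{theorem}\label{strong}
Let $X$ be an invariant log-concave field with $\Sigma\leq I$ on $\ell^2(V)$. Then $\cF_t=\sigma(B_s:s\leq t)$ up to null sets, for every $t$. Consequently $(X,W)\mapsto B$ is an equivariant isomorphism of probability spaces.
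\end{theorem}

The consequence follows because $X=\lim_{t\to\infty}\theta_t/t$ and $W_t=\theta_t-tX$.

\subsection{\normalsize earlier work and the tools}

$\mathbf{A})$ A stationary Gaussian sequence is Bernoulli exactly when its spectral measure is absolutely continuous, and over amenable groups factors of Bernoulli shifts are Bernoulli; see Ornstein \cite{O74} and Ornstein and Weiss \cite{OW87}. The second fact fails in general, by the work of Popa and Sasyk \cite{PS07} and Popa \cite{P06}. So (c) does not follow formally from (b).

The implication (b)$\Rightarrow$(a) is well known and holds for every square integrable field. For Gaussian fields the converse is a linear statement; see Backhausz and Vir\'ag \cite{BV17} and Hayes \cite{H17}. The idea of producing a factor of i.i.d.\ from the innovation process (\ref{inn}) is due to Nam, Sly and Zhang \cite{NSZ22}, who used it for the Ising model on trees.

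$\mathbf{B})$ In finite dimensions, the conditional law of $X$ given $\cF_t$ is Eldan's stochastic localization \cite{E13}, in the form of Lee and Vempala \cite{LV24}. The description (\ref{inn}) is in Klartag and Putterman \cite{KP23}. The formulas that we quote in Section 2 can be found in Klartag and Lehec \cite{KL25a}.

A measure is \emph{$t$-uniformly log-concave} if it is a log-concave measure multiplied by $e^{-t|x|^2/2}$. By Brascamp and Lieb \cite{BL76}, its Poincar\'e constant is at most $1/t$.

$\mathbf{C})$ The one deep result that we use is the Kannan--Lov\'asz--Simonovits inequality. There is a universal constant $C_0\geq1$ such that every log-concave probability measure $\nu$ on $\R^n$ with covariance at most $I$ satisfies
\begin{align}\label{kls}
\Var_\nu(f)\leq C_0\int|\nabla f|^2d\nu
\end{align}
for all locally Lipschitz $f\in L^2(\nu)$. This was proved recently by Bizeul, Klartag and Lehec \cite{BKL26}, Song and Zhang \cite{SZ26}, and Balasubramanian and Kasiviswanathan \cite{BK26}. A short proof is presented by Milman \cite{M26}.

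$\mathbf{D})$ Let $A_t$ be the conditional covariance of $X$ given $\cF_t$, for an isotropic log-concave vector in $\R^n$. Its operator norm admits no dimension-free bound at small times. Guan \cite{G24} showed that nevertheless few eigenvalues are large, so that $\E\mathrm{Tr}(A_t^2)\leq Cn$. Klartag and Lehec \cite{KL25b} turned such eigenvalue counts into a Hilbert--Schmidt bound for the Jacobian of the localization flow. Operator norm bounds for this Jacobian, with logarithmic losses, had been given by Mikulincer and Shenfeld \cite{MS24}. The first part of Lemma \ref{key} below follows the scheme of \cite{G24,KL25b}. The second part is an infinite volume form of the slicing theorem; compare \cite{KL26}, where slicing is derived from third moment bounds by stochastic localization.

\subsection{\normalsize outline of the proof}

Trace bounds in $\R^n$ control averages over a finite set of sites. In a non-amenable group a positive proportion of these sites lies on the boundary, so such bounds say nothing about a given site. We therefore count eigenvalues directly in infinite volume, using the trace of the algebra of equivariant random operators. The link with finite volume is Lemma \ref{conv}: conditional second and third moments converge in $\ell^2$, and not only entry by entry.

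Sections 2 and 3 give two estimates. The first says that the flow is stable at small times. It leads to Theorem \ref{strong} in Section 4. The second says that at large times $X$ looks like a linear Gaussian field at scale $t^{-1/2}$. In Section 5 this lets us hide an independent i.i.d.\ field in the fine digits of $X$ without changing the law of $X$. Repeating the step absorbs $W$ and gives (c). The final limiting argument is in the spirit of the Burton--Rothstein proof of Ornstein's theorem; see \cite{BKS00}.

We write $(e_v)$ for the standard basis of $\ell^2(V)$, $|\cdot|$ for the norm of a Hilbert space and $\|\cdot\|_{HS}$ for the Hilbert--Schmidt norm. The coordinate projection onto $F\subseteq V$ is $\Pi_F$. The identity of $\Gamma$ is $1_\Gamma$, and $O=\{1_\Gamma\}\times\{1,\dots,d\}$. The circle $\R/\mathbb{Z}$ is $\T$. The letter $C$ denotes universal constants. All $\sigma$-fields are completed.

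\section{the covariance process in infinite volume}

In Sections 2 to 4, $X$ is an invariant log-concave field with $\Sigma\leq I$. This section states Lemma \ref{key} and prepares its proof.

For a finite $F\subset V$, let $\cF^F_t$ be generated by $\theta_s(v)$ with $s\leq t$ and $v\in F$. Given $\cF_t^F$, the law of $\Pi_FX$ is its original law weighted by $\exp(\langle\Pi_F\theta_t,x\rangle-t|x|^2/2)$. Denote its mean, covariance and third central moment by $a_t^F$, $A_t^F$ and $\kappa_t^F$, all extended by zero outside $F$. For a vector $w$, let $\kappa_t^F(w)$ be the symmetric matrix $\kappa^F_t(w,\cdot,\cdot)$.

We have $a^F_t=a^F(t,\Pi_F\theta_t)$ for a smooth function $a^F(t,\cdot)$ whose derivative at $\Pi_F\theta_t$ is $A_t^F$. The process $B^F_t=\Pi_F\theta_t-\int_0^ta_s^Fds$ is a standard $(\cF^F_t)$-Brownian motion in $\R^F$, and
\begin{align}\label{sde}
da_t^F=A_t^FdB_t^F,\qquad dA_t^F=\sum_{v\in F}\kappa_t^F(e_v)\,dB_t^F(v)-(A_t^F)^2dt.
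\end{align}
The conditional law is $t$-uniformly log-concave. Hence $a^F(t,\cdot)$ is $t^{-1}$-Lipschitz and, for every symmetric matrix $Q$,
\begin{align}\label{bl}
0\leq A_t^F\leq t^{-1}I,\qquad \Var\big(\langle Q(\Pi_FX-a_t^F),\Pi_FX-a_t^F\rangle\,\big|\,\cF^F_t\big)\leq 4t^{-2}\|Q\|_{HS}^2.
\end{align}
By the Cauchy--Schwarz inequality, $\|\kappa_t^F(w)\|_{HS}\leq2t^{-3/2}|w|$.

Let $F$ increase to $V$ along a sequence. By martingale convergence, the entries of $a^F_t,A^F_t,\kappa^F_t$ converge almost surely and in $L^2$ to the corresponding conditional moments $a_t,A_t,\kappa_t$ of $X$ given $\cF_t$. We use these limits as jointly measurable versions. They are equivariant, and they inherit the bounds
\begin{align}\label{bl2}
0\leq A_t\leq t^{-1}I,\qquad \|\kappa_t(w)\|_{HS}\leq2t^{-3/2}|w|,\qquad w\in\ell^2(V).
\end{align}

For an equivariant random function $m\geq0$ on $V\times V$, invariance gives the mass transport identity
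\begin{align}\label{mtp}
\sum_{o\in O}\sum_{v\in V}\E\,m(o,v)=\sum_{o\in O}\sum_{u\in V}\E\,m(u,o).
\end{align}
The essentially bounded equivariant random operators on $\ell^2(V)$ form a von Neumann algebra. By (\ref{mtp}),
$$\tau(M)=\sum_{o\in O}\E\langle Me_o,e_o\rangle$$
is a faithful normal trace on it, with $\tau(I)=d$. Put $\|M\|_\tau=\tau(M^*M)^{1/2}$. We need the min-max principle for such traces (Fack and Kosaki \cite{FK86}, Proposition 2.2 and Lemma 2.5):
\begin{align}\label{minmax}
0\leq M\leq M'\quad\Longrightarrow\quad\tau\big(1_{(\lambda,\infty)}(M)\big)\leq\tau\big(1_{(\lambda,\infty)}(M')\big),\qquad\lambda>0.
\end{align}

For $0<s\leq t$, define $J_{s,t}$ by $\partial_tJ_{s,t}=A_tJ_{s,t}$ and $J_{s,s}=I$, that is, by the Dyson series. Define $J_{s,t}^F$ in the same way from $A^F_t$. By (\ref{bl}) and (\ref{bl2}), both satisfy
\begin{align}\label{triv}
|w|\leq|J_{s,t}w|\leq(t/s)|w|.
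\end{align}

\begin{lemma}\label{key}
\emph{(i)} For $0<\varepsilon<T$,
\begin{align}\label{jac}
\|J_{\varepsilon,T}\|_\tau^2\leq2d+CdT^2\log(T/\varepsilon).
\end{align}
\emph{(ii)} Suppose that $\Sigma=P$ is an orthogonal projection. Then $A_t=PA_tP\leq t^{-1}P$. The function $y(t)=\tau(P-tA_t)$ is non-increasing, and $y(t)\leq Cd/\log t$ for $t>1$.
\end{lemma}

\begin{lemma}\label{conv}
For $t>0$ and $v\in V$, as $F\uparrow V$,
$$\E|A_t^Fe_v-A_te_v|^2\to0,\qquad\E\|\kappa_t^F(e_v)-\kappa_t(e_v)\|_{HS}^2\to0.$$
\end{lemma}
\noindent\textbf{Proof}\ Let $v\in F$ and write $\E^F$ for the conditional expectation given $\cF_t^F$. Put $Z=\Pi_F(X-a_t)$ and $D=\Pi_Fa_t-a_t^F$. Then $\E[Z\,|\,\cF_t]=0$, the vector $D$ is $\cF_t$-measurable, and $\E^FD=0$. Therefore
\begin{align}\label{tot}
A_t^F=\Pi_F\E^F[A_t]\Pi_F+\E^F[D\otimes D].
\end{align}
In particular $\E^F[D\otimes D]\leq t^{-1}I$. Let $Y$ be a square integrable random vector in a Hilbert space. Applying the Cauchy--Schwarz inequality to each of its components, we get
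\begin{align}\label{bes}
\|\E^F[Y\otimes D]\|_{HS}^2\leq t^{-1}\E^F|Y-\E^FY|^2.
\end{align}
Take $Y=D_v$. Since $\E D_v^2\to0$, the $v$-th column of the last term in (\ref{tot}) tends to zero in $L^2$. The $v$-th column of the first term tends to $A_te_v$ in $L^2$, by martingale convergence in $\ell^2(V)$. This proves the first claim.

For the second, condition first on $\cF_t$ to get
\begin{align*}
\kappa_t^F(e_v)={}&\Pi_F\E^F[\kappa_t(e_v)]\Pi_F+\E^F\big[\Pi_FA_te_v\otimes D+D\otimes\Pi_FA_te_v\big]\\
&+\E^F\big[D_v\,(Z+D)\otimes(Z+D)\big].
\end{align*}
The first term tends to $\kappa_t(e_v)$ by martingale convergence. The second tends to zero by (\ref{bes}) with $Y=A_te_v$. Since $\E^FD_v=0$, the variance bound in (\ref{bl}) shows that the third has Hilbert--Schmidt norm at most $2t^{-1}(\E^FD_v^2)^{1/2}$. So it also tends to zero in $L^2$.
\qed\medskip

By bounded convergence on compact time intervals and a diagonal argument, we may pass to a subsequence of the sets $F$ with the following property. For almost every $(t,\omega)$, we have $A_t^F\to A_t$ strongly, and $\kappa_t^F(w)\to\kappa_t(w)$ in Hilbert--Schmidt norm for every $w\in\ell^2(V)$. We fix this subsequence. The Dyson series then gives
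\begin{align}\label{jconv}
\E|(J_{s,T}^F)^*e_v-J_{s,T}^*e_v|^2\to0,\qquad0<s\leq T.
\end{align}

\begin{lemma}\label{small}
For $s>0$ and $v\in V$,
\begin{align}\label{sm}
\int_0^s\E|A_te_v|^2dt=\Sigma(v,v)-\E A_s(v,v)\leq\big(\sqrt s\,|\Sigma e_v|+2C_0s\big)^2.
\end{align}
In particular $\int_0^s\|A_t\|_\tau^2dt\leq C_1ds$, where $C_1=(1+2C_0)^2$.
\end{lemma}
\noindent\textbf{Proof}\ We work first in a finite $F\ni v$ and write $X$ for $\Pi_FX$. By (\ref{sde}), the first two expressions in (\ref{sm}) both equal $\E\psi^2$, where $\psi=a_s^F(v)$. View $\psi$ as a function of $sX+\sqrt sG$, with $G$ standard Gaussian, and put $u(x)=\E\psi(sx+\sqrt sG)$. Gaussian integration by parts gives
$$\nabla u(x)=\sqrt s\,\E[G\psi\,|\,X=x],\qquad\nabla^2u(x)=s\,\E[(G\otimes G-I)\psi\,|\,X=x].$$
By Bessel's inequality, $\E|\nabla u(X)|^2\leq s\E\psi^2$ and $\E\|\nabla^2u(X)\|_{HS}^2\leq2s^2\E\psi^2$. Let $b=\E\nabla u(X)$. Two applications of (\ref{kls}) give
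$$\Var\big(u(X)-\langle b,X\rangle\big)\leq C_0\E|\nabla u(X)-b|^2\leq2C_0^2s^2\E\psi^2.$$
Since $\E X_v=0$ and $\E X_v^2\leq1$, we obtain
$$\E\psi^2=\E[X_vu(X)]\leq|\Sigma e_v||b|+2C_0s(\E\psi^2)^{1/2}\leq\big(\sqrt s\,|\Sigma e_v|+2C_0s\big)(\E\psi^2)^{1/2}.$$
This is (\ref{sm}) in finite volume.

Now let $F\uparrow V$. The integral over $[\varepsilon,s]$ converges by Lemma \ref{conv}. The integral over $[0,\varepsilon]$ is $O(\varepsilon)$ uniformly in $F$, and also in the limit by Fatou's lemma. This proves (\ref{sm}). The last claim follows from (\ref{sm}) when $s\leq1$, and from $\Sigma(v,v)\leq1$ when $s\geq1$.
\qed\medskip

The next lemma refines the third moment bounds of \cite{Le26,BKL26} under uniform log-concavity. The use of Bochner's formula follows Klartag \cite{K23}.

\begin{lemma}\label{third}
Let $Z$ be a centered $t$-uniformly log-concave vector in $\R^n$ with covariance $A$. For every vector $u$ and every symmetric matrix $Q$,
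\begin{align}\label{th}
\big(\E\langle u,Z\rangle\langle QZ,Z\rangle\big)^2\leq4C_0\langle(A-tA^2)u,u\rangle\,\|A^{1/2}QA^{1/2}\|_{HS}^2.
\end{align}
\end{lemma}
\noindent\textbf{Proof}\ Adding an independent Gaussian vector of covariance $\rho I$ gives a smooth positive density. The Hessian of its potential lies between $t(1+\rho t)^{-1}I$ and $\rho^{-1}I$. Letting $\rho\to0$ at the end, we may assume that $Z$ has such a density. The integrations by parts below are then standard; see \cite{BKL26}, Section 2.

The vector $Y=A^{-1/2}Z$ is isotropic, and the Hessian of its potential is at least $tA$. Let $L$ be the associated Laplacian. Put $w=A^{1/2}u$ and solve $-Lh=\langle w,\cdot\rangle$. Testing against linear functions gives $\E\nabla h(Y)=w$. By Bochner's formula, (\ref{kls}) and Jensen's inequality,
$$|w|^2=\E(Lh)^2\geq\E\|\nabla^2h\|_{HS}^2+t\,\E\langle A\nabla h,\nabla h\rangle\geq C_0^{-1}\E|\nabla h-w|^2+t\langle Aw,w\rangle.$$
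Thus $\E|\nabla h-w|^2\leq C_0\langle(A-tA^2)u,u\rangle$. With $M=A^{1/2}QA^{1/2}$, we have
$$\E\langle w,Y\rangle\langle MY,Y\rangle=2\E\langle\nabla h,MY\rangle=2\E\langle\nabla h-w,MY\rangle.$$
Since $\E|MY|^2=\|M\|_{HS}^2$, the Cauchy--Schwarz inequality gives (\ref{th}).
\qed

\section{Proof of Lemma \ref{key}}

$1)$ \textbf{counting the large singular values of the Jacobian}

For $\varepsilon\leq s\leq T$, put $N_s=J_{\varepsilon,s}^*J_{\varepsilon,s}$ and $K_s=J_{\varepsilon,s}^{-1}$. By (\ref{triv}), $K_s$ is a contraction. Since $I-K_s=\int_\varepsilon^sK_tA_t\,dt$, Lemma \ref{small} gives
$$\|I-K_s\|_\tau^2\leq s\int_0^s\|A_t\|_\tau^2dt\leq C_1ds^2.$$
We have $I-N_s^{-1}=(I-K_s)+K_s(I-K_s^*)$, so $\|I-N_s^{-1}\|_\tau\leq2\|I-K_s\|_\tau$. By Chebyshev's inequality,
$$\tau\big(1_{(2,\infty)}(N_s)\big)\leq16C_1ds^2.$$
From $J_{\varepsilon,T}=J_{s,T}J_{\varepsilon,s}$ and (\ref{triv}) we get $N_T\leq(T/s)^2N_s$. Apply (\ref{minmax}) with $\lambda=2T^2/s^2$. This yields
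$$\tau\big(1_{(\lambda,\infty)}(N_T)\big)\leq32C_1dT^2\lambda^{-1},\qquad2\leq\lambda\leq2T^2/\varepsilon^2.$$
Since $N_T\leq(T/\varepsilon)^2I$, integration in $\lambda$ proves (\ref{jac}).\medskip

$2)$ \textbf{the function $y$ and the initial value of $A_t$}

Assume now that $\Sigma=P$, and let $\alpha=\tau(P)\leq d$. Since $0\leq\E A_t\leq P$, almost surely $A_t$ vanishes on the kernel of $P$. Hence $A_t=PA_tP\leq t^{-1}P$ and $y\geq0$. By Lemma \ref{small}, $\tau(A_t)=\alpha-\int_0^t\tau(A_r^2)dr$. So $y$ is locally absolutely continuous, $y(0)=\alpha$, and
\begin{align}\label{q}
-y'(t)=q(t):=\tau(A_t-tA_t^2)\geq0,\qquad\int_0^\infty q(t)dt\leq\alpha.
\end{align}

We have $\|A_t-P\|_\tau^2=\tau(A_t^2)-2\tau(A_t)+\alpha$ and $\sum_{o\in O}|Pe_o|^2=\alpha$. Thus (\ref{sm}) gives $s^{-1}\int_0^s\|A_t-P\|_\tau^2dt\to0$ as $s\to0$. Choose $s_n\downarrow0$ such that
\begin{align}\label{sn}
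\|A_{s_n}-P\|_\tau\to0.
\end{align}

$3)$ \textbf{the evolution of the resolvent}

Fix $z>0$ and $o\in O$, and let $R^F=(A_t^F+zI)^{-1}$. By (\ref{sde}) and It\^o's formula,
$$\frac{d}{dt}\E\langle R^Fe_o,e_o\rangle=\E|A^F_tR^Fe_o|^2+\E\|(R^F)^{1/2}\kappa_t^F(R^Fe_o)\|_{HS}^2.$$
On compact subintervals of $(0,\infty)$ all terms are bounded uniformly in $F$. By Lemma \ref{conv}, the integrated form of this identity passes to the limit $F\uparrow V$, with $R=R_{t,z}=(A_t+zI)^{-1}$.

Next apply (\ref{mtp}) to
$$m(u,v)=|R^{1/2}\kappa_t(Re_u)e_v|^2=|R^{1/2}\kappa_t(e_v)Re_u|^2,$$
where the equality is the symmetry of $\kappa_t$. We obtain, for $0<s<t$,
\begin{align}\label{res}
\tau(R_{t,z})-\tau(R_{s,z})=\int_s^t\Big(\tau(A_r^2R_{r,z}^2)+\sum_{o\in O}\E\|R_{r,z}^{1/2}\kappa_r(e_o)R_{r,z}\|_{HS}^2\Big)dr.
\end{align}

$4)$ \textbf{the logarithmic determinant}

Let $\eta>0$, and integrate (\ref{res}) over $z\in(\eta,\infty)$. The left side becomes $\Delta_\eta(A_s)-\Delta_\eta(A_t)$, where $\Delta_\eta(M)=\tau(\log(M+\eta I))$. On the right, $\int_\eta^\infty A_r^2R_{r,z}^2dz\leq A_r$. Differentiating $\mathrm{Tr}(RHRH)$ in $z$, with $H=\kappa_r(e_o)$, we also find
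\begin{align*}
\int_\eta^\infty\|R_{r,z}^{1/2}HR_{r,z}\|_{HS}^2dz=\frac12\|R_{r,\eta}^{1/2}HR_{r,\eta}^{1/2}\|_{HS}^2\leq2C_0\langle(A_r-rA_r^2)e_o,e_o\rangle.
\end{align*}
In finite volume the last inequality is Lemma \ref{third} with $Q=R^{1/2}MR^{1/2}$, optimized over symmetric $M$ with $\|M\|_{HS}\leq1$. It passes to the limit by Lemma \ref{conv}. Together with (\ref{q}), this gives
\begin{align}\label{det}
\Delta_\eta(A_s)-\Delta_\eta(A_t)\leq\int_0^t\tau(A_r)dr+2C_0\alpha.
\end{align}

By the resolvent identity, $|\Delta_\eta(A_s)-\Delta_\eta(P)|\leq\eta^{-1}\sqrt d\,\|A_s-P\|_\tau$. So by (\ref{sn}) we may replace $A_s$ by $P$ in (\ref{det}). Since $A_t=PA_tP\leq t^{-1}P$,
$$\Delta_\eta(P)-\Delta_\eta(A_t)\geq\alpha\log(1+\eta)-\alpha\log(t^{-1}+\eta).$$
Letting $\eta\to0$, we arrive at
$$\alpha\log t\leq\int_0^t\tau(A_r)dr+2C_0\alpha.$$
Use $\tau(A_r)\leq\alpha$ for $r\leq1$ and $\tau(A_r)=(\alpha-y(r))/r$ for $r\geq1$. For $t>1$ this gives
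$$y(t)\log t\leq\int_1^t\frac{y(r)}{r}dr\leq(1+2C_0)\alpha,$$
which completes the proof.
\qed

\section{Proof of Theorem \ref{strong}}

Fix $T>0$ and $o\in O$, and put $f=\arctan\theta_T(o)$. Let $\mathcal{H}$ be the subspace of $L^2$ formed by the functions of $(B_s)_{s\leq T}$. By invariance, it is enough to show that $f\in\mathcal{H}$. Fix $\varepsilon\in(0,T)$ and a finite set $\Lambda\subset V$, and let $F\supseteq\Lambda\cup\{o\}$.\medskip

$1)$ \textbf{removing the early times and the distant sites}

For $t\in[\varepsilon,T]$ put $\beta_t^F=B_t^F-B_\varepsilon^F$ and $\beta_t=B_t-B_\varepsilon$. On this interval,
$$\Pi_F\theta_t=\Pi_F\theta_\varepsilon+\int_\varepsilon^ta^F(s,\Pi_F\theta_s)ds+\beta^F_t.$$
The drift is smooth and Lipschitz in space. Hence $\theta_T(o)$ is a Lipschitz function of the independent pair $(\Pi_F\theta_\varepsilon,\beta^F)$. Its gradient in the first variable is $(J^F_{\varepsilon,T})^*e_o$. Its Malliavin derivative in the second, at time $s$, is $(J^F_{s,T})^*e_o$.

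By (\ref{kls}) and tensorization, $\Pi_F\theta_\varepsilon=\varepsilon\Pi_FX+\Pi_FW_\varepsilon$ has Poincar\'e constant at most $\varepsilon+C_0\varepsilon^2$. Write
$$\E[f\,|\,\Pi_\Lambda\beta^F]=G^F(\Pi_\Lambda\beta^F),$$
where $G^F$ is a Borel function with $|G^F|\leq\pi/2$. We condition on $\Pi_\Lambda\beta^F$ and apply the Poincar\'e inequality in $\Pi_F\theta_\varepsilon$ and in the remaining Brownian motions. This gives
\begin{align}\label{loc}
\E\big(f-G^F(\Pi_\Lambda\beta^F)\big)^2\leq(\varepsilon+C_0\varepsilon^2)\E|(J^F_{\varepsilon,T})^*e_o|^2+\int_\varepsilon^T\E|\Pi_{V\setminus\Lambda}(J^F_{s,T})^*e_o|^2ds.
\end{align}

$2)$ \textbf{replacing $B^F$ by $B$}

Let $(U_r)$ be the Ornstein--Uhlenbeck semigroup on the Wiener space of $\R^\Lambda$-valued paths on $[\varepsilon,T]$. By (\ref{triv}) and Jensen's inequality, the Dirichlet energy of $G^F$ is at most $T^3/\varepsilon^2$. The spectral theorem gives
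\begin{align}\label{ou}
\|G^F-U_rG^F\|_2^2\leq rT^3/\varepsilon^2.
\end{align}
Define $U_rG^F$ at every path by Mehler's formula. Since $|G^F|\leq\pi/2$, the Cameron--Martin formula shows that
$$|U_rG^F(\omega+h)-U_rG^F(\omega)|\leq c_r\Big(\int_\varepsilon^T|h'(s)|^2ds\Big)^{1/2}$$
for every path $\omega$ and every Cameron--Martin path $h$. The constant $c_r$ depends only on $r$.

The path $\Pi_\Lambda\beta^F-\Pi_\Lambda\beta$ has derivative $\Pi_\Lambda(a_s-a_s^F)$. As $\Lambda$ is finite, $\int_\varepsilon^T\E|\Pi_\Lambda(a_s-a_s^F)|^2ds\to0$ when $F\uparrow V$. Therefore
\begin{align}\label{rep}
\|U_rG^F(\Pi_\Lambda\beta^F)-U_rG^F(\Pi_\Lambda\beta)\|_2\to0.
\end{align}

$3)$ \textbf{passing to the limit}

The variable $U_rG^F(\Pi_\Lambda\beta)$ belongs to $\mathcal{H}$. Combine (\ref{loc}), (\ref{ou}) and (\ref{rep}). Let $F\uparrow V$, using (\ref{jconv}), and then let $r\to0$. We get
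$$\dist(f,\mathcal{H})^2\leq(\varepsilon+C_0\varepsilon^2)\E|J_{\varepsilon,T}^*e_o|^2+\int_\varepsilon^T\E|\Pi_{V\setminus\Lambda}J_{s,T}^*e_o|^2ds.$$
The integral tends to zero as $\Lambda\uparrow V$, by dominated convergence. Since $\tau$ is a trace, $\E|J_{\varepsilon,T}^*e_o|^2\leq\|J_{\varepsilon,T}\|_\tau^2$. By (\ref{jac}), the first term is $O(\varepsilon\log(1/\varepsilon))$. Letting $\varepsilon\to0$ gives $f\in\mathcal{H}$.
\qed

\section{isomorphism with the Bernoulli shift}

We first reduce to the case where the covariance is a projection.

\begin{lemma}\label{white}
Let $X$ be an invariant log-concave field with absolutely continuous covariance. There is an equivariant field $Y=(Y_v)_{v\in V}$ with $H(Y)=H(X)$ which is log-concave and whose covariance is an orthogonal projection.
\end{lemma}
\noindent\textbf{Proof}\ Identify $H(X)$ with an invariant subspace of $\ell^2(\Gamma\times\mathbb{N})$. Define $S$ on finitely supported vectors by $Se_v=X_v$. For each basis vector $w$ of $\ell^2(\Gamma\times\mathbb{N})$, the function $v\mapsto\langle X_v,w\rangle$ is square summable, by equivariance. So $S^*$ is densely defined and $S$ is closable.

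The partial isometry $S_0$ in the polar decomposition of the closure commutes with $\Gamma$ and maps $\ell^2(V)$ onto $H(X)$. Put $Y_v=S_0e_v$. Its covariance is the projection $S_0^*S_0$. Its finite dimensional marginals are weak limits of linear images of marginals of $X$, so they are log-concave.
\qed\medskip

The fields $X$ and $Y$ generate the same $\sigma$-field, so they are isomorphic, and one is faithful if the other is. In the next two lemmas we assume that $\Sigma=P$ is a projection. By Theorem \ref{strong}, $X=\Xi(B)$ for an equivariant measurable map $\Xi$, and $a_t$ is a function of $(B_s)_{s\leq t}$.

\begin{lemma}\label{lin}
Let $0<t<t'$ and $\zeta(v)=\int_t^{t'}r^{-1}dB_r(v)$. For $o\in O$,
$$\E\Big(X_o-a_t(o)-\sum_{v\in V}P(o,v)\zeta(v)\Big)^2\leq\frac1{t'}+\frac{2y(t)}{t}.$$
\end{lemma}
\noindent\textbf{Proof}\ Put $p=P(o,o)\leq1$ and $\sigma^2=1/t-1/t'$. The $\zeta(v)$ are independent $N(0,\sigma^2)$ variables, independent of $\cF_t$. So the sum has variance $p\sigma^2$ and is orthogonal to $a_t(o)$. Also $\E(X_o-a_t(o))^2=\E A_t(o,o)\leq p/t$.

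Since $dB_r=(X-a_r)dr+dW_r$, we have $\E X_o\zeta(v)=\int_t^{t'}r^{-1}\E A_r(o,v)dr$. By Lemma \ref{key}(ii), $A_rP=A_r$ and $p-r\E A_r(o,o)\leq y(r)\leq y(t)$. Hence the covariance of $X_o$ with the sum is at least $(p-y(t))\sigma^2$. Expanding the square gives the bound $p/t-p\sigma^2+2y(t)\sigma^2$, which implies the claim.
\qed\medskip

\begin{lemma}\label{hide}
Suppose that $X$ is faithful. Let $\xi=(\xi(g))_{g\in\Gamma}$ be i.i.d.\ uniform on $\T$ and independent of $B$. For every $\delta>0$ there is an equivariant automorphism $(B,\xi)\mapsto(B',\xi')$ of the probability space such that $X'=\Xi(B')$ has the following properties.

\emph{(i)} $\|X'_v-X_v\|_2\leq\delta$ for all $v\in V$.

\emph{(ii)} There is an equivariant $\T$-valued field $\xi^*$, which is a function of $X'$, such that $\E\,\dist(\xi^*(g),\xi(g))\leq4\delta$ for all $g\in\Gamma$.
\end{lemma}
\noindent\textbf{Proof}\ $1)$ \textbf{choice of the parameters}

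As $P\neq0$, we can fix $o\in O$ with $p=P(o,o)>0$. Let $G$ be a standard normal variable and let $\{x\}$ be the fractional part of $x$. Choose $\ell>0$ so small that the distribution function $\varphi$ of $\{pG/\ell\}$ satisfies $|\varphi(x)-x|\leq\delta$ on $[0,1]$. Choose a finite symmetric set $K\subset\Gamma\setminus\{1_\Gamma\}$ with
\begin{align}\label{K}
\sum_{g\notin K\cup\{1_\Gamma\}}P(o,go)^2\leq\delta^2\ell^2.
\end{align}

For each $g\neq1_\Gamma$, some $X_{gv}-X_v$ is a nonzero centered log-concave variable, and so has no atoms. Thus the action of $\Gamma$ on the law of $X$ is essentially free. A Borel graph of degree at most $|K|$ has a proper Borel colouring with $m=|K|+1$ colours (\cite{KST99}, Proposition 4.6). Hence there is an equivariant function $c:\Gamma\to\{1,\dots,m\}$ of $X$ with $c(g)\neq c(gk)$ for all $g\in\Gamma$ and $k\in K$.

Put $t_j=t_1L^{j-1}$ and $\sigma_j^2=1/t_j-1/t_{j+1}$. Since $y(t)\to0$, we can take $t_1$ and $L$ so large that $2t_1^{-1/2}\leq\delta$ and
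\begin{align}\label{times}
\sum_{j=1}^m\sigma_j^{-2}\Big(\frac1{t_{j+1}}+\frac{2y(t_j)}{t_j}\Big)\leq\delta^2\ell^2.
\end{align}
Since $X$ is measurable with respect to $\bigvee_t\cF_t$, we may also assume that there is an equivariant $\cF_{t_1}$-measurable colouring $\tilde c$ with $\mathbb{P}(\tilde c(g)\neq c(g))\leq\delta/m$. Define
$$S_j=\{g\in\Gamma:\ \tilde c(g)=j,\ \ \tilde c(gk)\neq j\text{ for all }k\in K\},\qquad1\leq j\leq m.$$
These random sets are disjoint and $\cF_{t_1}$-measurable, and
\begin{align}\label{col}
\mathbb{P}\big(g\in S_{c(g)}\big)\geq1-\delta.
\end{align}

$2)$ \textbf{reading the fine digits of $X$}

Let $G_j(v)=\sigma_j^{-1}\int_{t_j}^{t_{j+1}}r^{-1}dB_r(v)$. Put $u_j(g)=\varphi(\{pG_j(go)/\ell\})$, which is uniform on $\T$. For $g\in S_j$ put
$$b_j(g)=\frac1\ell\Big(\frac{a_{t_j}(go)}{\sigma_j}+\sum_{v\notin S_jo}P(go,v)G_j(v)\Big).$$
For such $g$,
$$\frac{X_{go}}{\ell\sigma_j}=b_j(g)+\frac{pG_j(go)}{\ell}+\frac1\ell\sum_{h\in S_j\setminus\{g\}}P(go,ho)G_j(ho)+\frac{\rho_j(g)}{\ell\sigma_j},$$
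where $\rho_j(g)$ is the error estimated in Lemma \ref{lin} with $t=t_j$ and $t'=t_{j+1}$.

Regard the last two terms as random variables on the event $\{g\in\bigcup_jS_j\}$, with $j$ the index for which $g\in S_j$. Each has $L^2$ norm at most $\delta$. For the first, this follows from (\ref{K}), because $S_j$ is independent of $G_j$ and $g^{-1}h\notin K$ for $g,h\in S_j$. For the second it follows from (\ref{times}). Also $u_j(g)$ is within $\delta$ of $pG_j(go)/\ell$ in $\T$. Hence
\begin{align}\label{read}
\sum_{j=1}^m\E\Big[1_{\{g\in S_j\}}\,\dist\Big(\frac{X_{go}}{\ell\sigma_j},\,u_j(g)+b_j(g)\Big)\Big]\leq3\delta,
\end{align}
where the distance is taken in $\T$.\medskip

$3)$ \textbf{writing $\xi$ into these digits}

Consider the increments of $B(go)$ on $[t_j,t_{j+1}]$. Their conditional law given $u_j(g)$ has no atoms. So they can be identified, in the same way for all $g$, with a pair $(u_j(g),w_j(g))$ of independent uniform variables.

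Define a transformation $\Theta_j$ of $(B,\xi)$ as follows. For every $g\in S_j$, replace
$$\big(u_j(g),\,\xi(g)\big)\qquad\text{by}\qquad\big(\xi(g)-b_j(g),\ u_j(g)+b_j(g)\big)\in\T^2.$$
Leave unchanged the variables $w_j(g)$, all other increments of $B$, and all other values of $\xi$. The set $S_j$ and the numbers $b_j(g)$ depend only on the unchanged variables. Given those variables, the replaced pairs are independent and uniform on $\T^2$. Thus $\Theta_j$ is an equivariant measure preserving involution.

Let $(B',\xi')=\Theta_m\circ\cdots\circ\Theta_1(B,\xi)$. Then $B'=B$ on $[0,t_1]$, so the sets $S_j$ and the field $a_{t_1}$ are the same for $B$ and $B'$. Both $X_v$ and $X_v'$ are within $t_1^{-1/2}$ of $a_{t_1}(v)$ in $L^2$. This proves (i).

Let $g\in S_j$. The steps before $\Theta_j$ do not change $\xi(g)$. The steps after $\Theta_j$ do not change $B$ on $[0,t_{j+1}]$. Therefore $u_j(g)+b_j(g)$, computed from $B'$, equals $\xi(g)$. Put
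$$\xi^*(g)=\frac{X'_{go}}{\ell\sigma_{c'(g)}}\pmod 1,$$
where $c'$ is the colouring $c$ computed from $X'$. Since $B'$ has the law of $B$, we may apply (\ref{col}) and (\ref{read}) to $B'$. This proves (ii).
\qed\medskip

\noindent\textbf{Proof of Theorem \ref{main}}

Assume (b). The mean zero part of $L^2([0,1]^\Gamma)$ has an orthonormal basis of finite tensor products, which $\Gamma$ permutes with finite stabilizers. So it is contained in a multiple of the regular representation, and (a) follows. Clearly (c) implies (b).

Assume (a). By Lemma \ref{white} we may suppose that $\Sigma$ is a projection. Then $X=\Xi(B)$ by Theorem \ref{strong}, which gives (b).

Suppose in addition that $X$ is faithful, and let $\mu$ be its law. Let $\Omega$ be the probability space of $B$. It is isomorphic to $([0,1],dx)^\Gamma$. Call an equivariant field $Y$ on $\Omega$ \emph{complemented} if it has law $\mu$ and there is an equivariant i.i.d.\ field $U$, with uniform marginals and independent of $Y$, such that $(Y,U)$ generates the $\sigma$-field of $\Omega$. By Theorem \ref{strong}, $X$ is complemented.

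We claim the following. If $Y$ is complemented, $f\in L^2(\Omega)$ and $\varepsilon>0$, then there is a complemented field $Y'$ with
\begin{align}\label{step}
\max_{o\in O}\|Y'_o-Y_o\|_2\leq\varepsilon,\qquad\dist\big(f,L^2(\sigma(Y'))\big)\leq\varepsilon.
\end{align}
Identify each $U(g)$ with an infinite sequence of independent uniform variables. For $k$ large, $f$ is within $\varepsilon/4$ of a function of $Y$ and of the first $k$ terms of these sequences. Encode the first $k$ terms at $g$ as one uniform variable $\xi(g)\in\T$, and the remaining terms as $d$ Brownian motions. Then $\|f-\Phi(Y,\xi)\|_2\leq\varepsilon/2$ for some bounded Lipschitz function $\Phi$ of finitely many coordinates.

Apply Theorem \ref{strong} to $Y$ and these Brownian motions. The resulting innovation process is independent of $\xi$, and together with $\xi$ it generates the $\sigma$-field of $\Omega$. Apply Lemma \ref{hide} to this pair, and let $Y'=\Xi(B')$. By Theorem \ref{strong} again, $B'$ splits into $Y'$ and an independent Brownian field $W'$. So $Y'$ is complemented, with complement $(W',\xi')$. If $\delta$ is small enough, then $\|\Phi(Y',\xi^*)-\Phi(Y,\xi)\|_2\leq\varepsilon/2$, and (\ref{step}) follows.

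Finally, let $(f_n)$ be a dense sequence in $L^2(\Omega)$ in which every term occurs infinitely often. Using (\ref{step}), we construct successively complemented fields $Y^{(n)}$, and bounded Lipschitz functions $\Phi_n$ of finitely many coordinates, with
$$\|f_n-\Phi_n(Y^{(n)})\|_2\leq2^{-n}.$$
At step $n+1$ we take $\varepsilon$ so small that $\max_{o\in O}\|Y_o^{(n+1)}-Y_o^{(n)}\|_2\leq2^{-n-1}$ and
$$\|\Phi_k(Y^{(n+1)})-\Phi_k(Y^{(n)})\|_2\leq2^{-n-1},\qquad k\leq n.$$
The fields $Y^{(n)}$ converge coordinatewise in $L^2$ to an equivariant field $Y^{(\infty)}$ with law $\mu$, and $\|f_n-\Phi_n(Y^{(\infty)})\|_2\leq2^{1-n}$. Hence $Y^{(\infty)}$ generates the $\sigma$-field of $\Omega$. It is therefore an isomorphism from $\Omega$ onto $(\R^V,\mu)$, which proves (c).
\qed\medskip

\begin{remark}\label{ex}\upshape
Here is an example without uniform convexity. Let $\Gamma$ be generated by $s_1,\dots,s_d$, let $\Gamma_n$ be normal subgroups of finite index decreasing to $\{1_\Gamma\}$, and let $1<p<2$. Consider the random surface $\phi$ on $\Gamma/\Gamma_n$, taken modulo constants, with density proportional to
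$$\exp\Big(-\sum_{g,i}|\phi(gs_i)-\phi(g)|^p\Big).$$
Its gradients $X_{(g,i)}=\phi(gs_i)-\phi(g)$ satisfy, by the Brascamp--Lieb inequality,
$$\Var\Big(\sum_vc_vX_v\Big)\leq\frac1{p(p-1)}\sum_vc_v^2\,\E|X_v|^{2-p}.$$
Taking one term bounds $\E X_v^2$, and then the covariance operator, uniformly in $n$. So every weak limit point of the gradients, lifted to $\Gamma$, is an invariant log-concave field with bounded covariance. By Theorem \ref{main} it is a factor of i.i.d., and it is Bernoulli if it is faithful.
\end{remark}

\begin{remark}\upshape
The map in Theorem \ref{strong} involves no choices, so it commutes with every permutation of $V$ that preserves the law of $X$. For instance, a log-concave field with bounded covariance on a regular tree, invariant under all automorphisms, is a factor of i.i.d.\ for the full automorphism group. The isomorphism in Theorem \ref{main}(c) is only shown to commute with $\Gamma$. We do not claim that any of these maps is finitary.
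\end{remark}

\end{document}
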